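\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\rg}{\mathbf g}
\newcommand{\rh}{\mathbf h}
\newcommand{\rw}{\mathbf w}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fh}{\mathfrak h}
\newcommand{\bL}{\mathbf L}
\newcommand{\bO}{\mathbf O}
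\newcommand{\bphi}{\boldsymbol\phi}
\newcommand{\coinf}{C_{\rm c}^\infty}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{The Hartle-Hawking-Israel state for interacting fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a massive scalar quantum field with a polynomial self-interaction, in renormalized perturbation theory, on a smooth spacetime of dimension $d\geq3$ with a stationary bifurcate Killing horizon and a wedge reflection. The Cauchy surface is compact or asymptotically flat. The main example is the $\lambda\phi^4$ theory on the Kruskal spacetime.

We prove, to all orders in $\lambda$ and with no cutoff on the interaction, that there is a Killing invariant Hadamard state on the whole spacetime which is thermal at the Hawking temperature in the exterior region. This establishes in perturbation theory a conjecture of Jacobson.

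The state is the only temperate Hadamard state satisfying the double KMS condition, and no such state exists at any other temperature. We obtain it from a differential equation in the coupling constant, which replaces the path integral over half of the Euclidean section.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is a self-interacting quantum field in equilibrium with a black hole. Hartle and Hawking \cite{HH} and Israel \cite{I} predicted that the Kruskal spacetime carries a state which is regular across the horizon and thermal in the exterior, at the temperature $\kappa/2\pi$ fixed by the surface gravity $\kappa$.

For \emph{free} fields this is now a theorem. Kay \cite{K} constructed the Hartle-Hawking-Israel (HHI) state in the two exterior wedges, and Kay and Wald \cite{KW} proved uniqueness and thermality results. Sanders \cite{S} obtained a Hadamard state on the whole spacetime for static horizons. G\'erard \cite{G} did so for stationary ones.

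The thermodynamic interpretation of black holes requires the same to be true of \emph{interacting} matter. Gibbons and Perry \cite{GP} argued for this from the periodicity of Euclidean Feynman diagrams. Sewell \cite{Se} derived thermality from axioms on a state whose existence is assumed. Jacobson \cite{J} proposed to define the state by a path integral over half of the Euclidean section. He gave formal arguments that it is regular, invariant and thermal for every static bifurcate horizon, and expected an extension to stationary horizons. Sanders \cite{S} records the existence of this state as a conjecture of Jacobson and leaves it open, also in perturbation theory.

On de Sitter spacetime the state has been constructed to all orders by Hollands \cite{H} and by Marolf and Morrison \cite{MM}, and non-perturbatively in two dimensions, see \cite{BJM}. These constructions rely on maximal symmetry. Fredenhagen and Lindner \cite{FL} constructed perturbative KMS states on Minkowski spacetime, and their method is discussed for the Schwarzschild exterior in \cite{Ru}. It works in a region where the Killing field is time-like and gives no information on the horizon. For static horizons, Higuchi and Lima \cite{HL} identified the Euclidean perturbation series with the Schwinger-Keldysh series of the double KMS state. To our knowledge, a renormalized interacting HHI state, with a proof of its regularity across the horizon, has not been constructed on any black hole spacetime. We give such a construction here.

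\subsection{Results}

\subsubsection{The spacetime}
Let $(M,\rg)$ be globally hyperbolic, with a Killing field $V$ which vanishes on a compact bifurcation surface $\cB$ and is time-like in the two wedges $\cM^\pm$. We assume that a wedge reflection $R$ exchanges $\cM^+$ and $\cM^-$, and that a Cauchy surface $\Sigma\supset\cB$ is compact or asymptotically flat. The precise conditions are (H1), (H2) in Sect.~\ref{sec:geo}. They hold for the Kruskal spacetime, for its higher dimensional analogues, and for the subextremal Reissner-Nordstr\"om spacetime up to its Cauchy horizons. We set
\[
\beta=2\pi/\kappa .
\]

\subsubsection{The interacting field}
We add to the Lagrangian of the neutral Klein-Gordon field of mass $m>0$ a term $\lambda L$. Here $L$ is a real scalar polynomial in $\phi$ and its covariant derivatives, contracted with the metric, for example $L=-\phi^4$. The theory is renormalized in the local and covariant way of Hollands and Wald, see (H3) in Subsect.~\ref{sec:T}.

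This gives a net $\fA(\cdot)$ of $*$-algebras over $\cc[[\lambda]]$, generated by the interacting local fields and their time-ordered products. The Killing flow acts on $\fA=\fA(M)$ by automorphisms $\alpha_t$, and $R$ acts by an antilinear automorphism $\theta$.

A state on $\fA$ is \emph{Hadamard} if at each order in $\lambda$ all its normal ordered correlation functions in the interaction picture are smooth. This is the usual class of states in perturbation theory, see \cite{HR}. It is \emph{temperate} if these functions and their derivatives grow at most polynomially at spatial infinity. It is \emph{double $\beta$-KMS} if, for $A\in\fA(\cM^+)$ and $A'\in\fA(\cM^+\cup\cM^-)$, the function $\omega(A'\alpha_tA)$ continues analytically to $t+i\beta/2$, where it equals $\omega(A'\theta\alpha_tA^*)$. See Subsect.~\ref{sec:states} for details.

\subsubsection{Main result}
\begin{theorem}\label{thm:main}
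Assume {\rm (H1)--(H3)}. There exists a state $\omega_{\rm HHI}:\fA\to\cc[[\lambda]]$, equal to the free HHI state for $\lambda=0$, with the following properties.
\begin{enumerate}
\item $\omega_{\rm HHI}$ is a temperate Hadamard state on all of $M$. In particular the expectation value of every interacting local field, such as the stress-energy tensor, is smooth across the horizon at each order in $\lambda$.
\item $\omega_{\rm HHI}$ is invariant under $\alpha_t$ and is double $\beta$-KMS. Its restriction to $\fA(\cM^+)$ is a KMS state at the Hawking temperature $\kappa/2\pi$.
\item $\omega_{\rm HHI}$ is the only temperate Hadamard state which is double $\beta$-KMS.
\item If a temperate Hadamard state is double $\beta'$-KMS for some $\beta'\in\rr[[\lambda]]$ with positive constant term, then $\beta'=\beta$.
\end{enumerate}
\end{theorem}
The proof is completed in Sect.~\ref{sec:proof}.

\subsubsection{Some comments}
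The theorem concerns formal power series, and nothing is claimed about their convergence. The metric need not be static or analytic, and $L$ need not be renormalizable by power counting. The coupling is constant on all of $M$, including the black hole interior and spatial infinity. Temperateness is automatic if $\Sigma$ is compact. Otherwise some growth condition is needed in (3) even for the free field, which can be shifted by an exponentially growing stationary solution.

\subsection{Main ideas of the construction}
Interacting fields cannot in general be restricted to $\Sigma$ as operators, so the interaction has to be switched on in a layer of positive thickness. Near $\cB$ such a layer leaves the wedges and enters the region where $V$ is space-like. The perturbation of the Killing generator is therefore not the difference of a right and a left observable, and the perturbation theory of KMS states \cite{A,FL} does not apply directly.

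\subsubsection{A differential equation in the coupling constant}
We first cut off the interaction near spatial infinity by a function $g$, and look for a vector $\Omega(\lambda)$ in the Fock space of the free HHI state. Differentiating Jacobson's path integral in $\lambda$ suggests the equation
\begin{equation}\label{eq:intro}
\nabla^\Sigma\Omega=\int_{\Sigma^+}\int_0^{\beta/2}g(y)\,\bL(is,y)\Omega\;N(y)\,ds\,d\sigma(y).
\end{equation}
Here $\bL$ is the interacting field associated to $L$, $N$ is the lapse, and $\nabla^\Sigma$ plays the role of the derivative in $\lambda$ at fixed Cauchy data. The right hand side involves a single Lorentzian field, and its continuation to imaginary Killing time is supplied by the KMS property at the previous order. No Euclidean renormalization is needed.

\subsubsection{The bifurcation surface}
A priori \eqref{eq:intro} makes sense only weakly. The central point is that it has a solution with smooth wave functions. Near $\cB$ the vector $\bL(x)\Omega$ has two continuations. One is in Killing time, by the KMS property. The other is in Kruskal coordinates and holds modulo smooth terms, by the microlocal spectrum condition. The two-constants theorem shows that they agree up to a bounded error. The singularity of the Euclidean integral then cancels the one caused by the sharp time in $\nabla^\Sigma$. Once this is known, a limit of Araki's first order formula gives the KMS property at the next order.

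\subsubsection{The adiabatic limit}
The vectors obtained in this way grow at most polynomially with the radius of the cutoff. We compare two cutoffs by an energy estimate on the Euclidean section. This gives both the adiabatic limit and uniqueness, without a cluster expansion.

\subsection{Notation}
The flow of $V$ is $\Phi_t$, and $f_t=f\circ\Phi_{-t}$. Integrals over $M$ use the metric volume. Analytic statements about formal series are meant coefficient by coefficient. The letter $C$ denotes a large integer which may change from line to line. It is also used as an exponent and as the order of a norm.

We write $\cC^+$ for the closed cone of covectors which are nonnegative on future directed vectors, and $\cC^-=-\cC^+$. Both contain $0$. Wavefront sets are defined with the Fourier transform $\int e^{-i\xi x}u(x)dx$. For distributions with values in a Hilbert space, decay is measured in norm \cite{SVW}.

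\section{The spacetime}\label{sec:geo}
We state the geometric hypotheses and fix coordinates near $\cB$ and near infinity.

\subsection{Hypotheses}
\begin{itemize}
\item[(H1)] $(M,\rg)$ is connected, oriented and globally hyperbolic, of dimension $d\geq3$. $V$ is a complete Killing field. Its zero set $\cB$ is a compact, connected, orientable submanifold of codimension $2$, contained in a smooth space-like Cauchy surface $\Sigma$, and $V$ is time-like on $\Sigma\setminus\cB$. There is an isometric involution $R$ of $M$ which reverses the time orientation, fixes $\cB$ pointwise, and preserves $V$ and $\Sigma$.
\end{itemize}
We recall some consequences from \cite[Sect.~2]{S}, \cite[Sect.~2]{G}. One has $\Sigma=\Sigma^-\cup\cB\cup\Sigma^+$, with $V$ future directed on $\Sigma^+$. The spacetime is the disjoint union of $J(\cB)$ and the wedges $\cM^\pm=D(\Sigma^\pm)$. The map $(t,y)\mapsto\Phi_t(y)$ identifies $\rr\times\Sigma^+$ with $\cM^+$, and
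\[
\rg=-N^2dt^2+\rh_{ij}(dy^i+\rw^idt)(dy^j+\rw^jdt),
\]
with coefficients independent of $t$. The volume is $N\,dt\,d\sigma$. We transport these coordinates to $\cM^-$ by $R$, so that $t$ runs towards the past there.
\begin{itemize}
\item[(H2)] Either $\Sigma$ is compact, or $\Sigma^+$ is the union of a relatively compact subset of $\Sigma$ and finitely many ends $\{y\in\rr^{d-1}:|y|>r_0\}$. In each end, the difference between $\rg$ and $-dt^2+dy^2$ tends to $0$ with all its derivatives as $|y|\to\infty$.
\end{itemize}

\subsection{Coordinates near the bifurcation surface}
The normal exponential map of $\cB$ gives coordinates $(T,X,\varpi)$ on a neighborhood $\cU=\{T^2+X^2<\delta^2\}\times\cB$. Isometries fixing $\cB$ are linear in $(T,X)$, hence
\[
V=\kappa(X\partial_T+T\partial_X),\qquad R(T,X,\varpi)=(-T,-X,\varpi).
\]
At $\cB$ the metric is $-dT^2+dX^2$ plus the metric of $\cB$. The volume is $\mathrm J\,dT\,dX\,d\varpi$, with $\mathrm J$ invariant under $V$ and $R$.

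We may take $\{T=0\}$ tangent to $\Sigma$ at $\cB$. After a $C^1$-small, $R$-symmetric deformation of $\Sigma$ near $\cB$, and after decreasing $\delta$, we have $\Sigma\cap\cU=\{T=0\}$. The point $(t,u,\varpi)$ of $\cM^+$ then has coordinates
\[
T=u\sinh\kappa t,\qquad X=u\cosh\kappa t.
\]
The function $N/u$ is smooth and positive up to $\cB$, and $\rw/N\to0$ at $\cB$. Together with (H2) this gives
\begin{equation}\label{eq:unif}
\sup_{\Sigma^+}|\rw|_{\rh}/N<1.
\end{equation}

\subsection{Slabs}
Fix a smooth function $r\geq1$ on $M$, invariant under $\Phi_t$ and $R$. We take $r=|y|$ far out in the ends of the wedges and $r=1$ outside the ends. In particular $r=1$ near $J(\cB)$.

A \emph{slab} is the union of a compact set containing $\cB$ and a set $\{x\in\cM^+\cup\cM^-:|t|\leq t_0\}$. Norms on slabs and on $\Sigma$ are defined by a finite atlas which includes the asymptotic coordinates.

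Let $D_a$ be the domain of dependence of $\Sigma\cap\{r\leq a\}$. Since $|dr|\leq C|dt|$ on causal vectors in the wedges, every slab $\cO$ satisfies
\begin{equation}\label{eq:speed}
\Phi_t(\cO\cap\{r\leq a\})\subset D_{a+C\langle t\rangle},\qquad J(D_a)\cap\cO\subset\{r\leq a+C\},
\end{equation}
where $\langle t\rangle=(1+t^2)^{1/2}$.

Let $P=-\Box_{\rg}+m^2$, and let $\varrho h$ denote the Cauchy data on $\Sigma$ of a solution of $Ph=0$. By the energy estimates, $\Phi_t$ induces a strongly continuous, hence exponentially bounded, group on each space $H^{k+1}(\Sigma)\oplus H^k(\Sigma)$. We write $|h|_{k,a}$ for the $C^k$ norm of $\varrho h$ on $\{r\leq a\}$, and similarly for solutions in several variables. Then
\begin{equation}\label{eq:energy}
\|h\circ\Phi_t\|_{C^k(\cO\cap\{r\leq a\})}\leq Ca^Ce^{C|t|}\,|h|_{C,a+C\langle t\rangle}.
\end{equation}

\section{Free fields and time-ordered products}\label{sec:free}
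This section describes the Fock representation of the free HHI state, and the action of time-ordered products on its smooth vectors.

\subsection{The free HHI state}\label{sec:freeHHI}
Conditions (H1), (H2) imply the hypotheses of \cite{G}. By \cite[Thm.~1.1 and Sect.~9]{G} there is a unique quasi-free Hadamard state for $P$ which extends the double $\beta$-KMS state of $\cM^+\cup\cM^-$. Test functions supported in $\cM^+\cup\cM^-$ are dense in its one-particle space.

By uniqueness the state is invariant under charge conjugation, under $\Phi_t$, and antilinearly under $R$. It therefore defines a state of the neutral field, with two-point function $\Lambda(\bar f,f')=(e(f)|e(f'))$. Here $e:\coinf(M)\to\fh$ is a linear map with dense range in a Hilbert space. There are a selfadjoint operator $H$ and an antiunitary involution $j$ on $\fh$ such that $e^{itH}e(f)=e(f_t)$ and $je(f)=e(\bar f\circ R)$. The double KMS property reads
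\begin{equation}\label{eq:onepart}
e^{-\beta H/2}e(f)=e(f\circ R),\qquad f\in\coinf(\cM^+).
\end{equation}
On the bosonic Fock space over $\fh$, with vacuum $\Omega_0$, we set
\[
\phi(f)=a^*(e(f))+a(e(\bar f)),\qquad U^0_t=\Gamma(e^{itH}),\qquad\Theta_0=\Gamma(j).
\]

\subsection{Smooth vectors}
Each $\psi\in\fh$ defines a solution $u_\psi(f)=(e(\bar f)|\psi)$. Let $\fh_k$ be the Hilbert space of those $\psi$ for which
\[
\|\psi\|_k^2=\|\psi\|^2+\|\varrho u_\psi\|^2_{H^{k+1}\oplus H^k}<\infty .
\]
The group $e^{itH}$ is strongly continuous on $\fh_k$, and $j$ is bounded on $\fh_k$. On a slab, each derivative of $u_\psi$ is bounded by some $C\|\psi\|_C$. We set
\[
\cD_p=\bigcap_k\bigoplus_{n\leq p}\otimes_{\rm s}^n\fh_k,\qquad\cD=\bigcup_p\cD_p,
\]
and keep the notation $\|\cdot\|_k$ for the norms on $\cD_p$. We show in Appendix~\ref{app:1} that $e$ is a distribution with values in each $\fh_k$, uniformly on slabs. In particular $\cD$ is dense.

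The interaction will be cut off at $r\sim\ell$. The following terms keep track of the dependence on $\ell\geq1$.

\begin{definition}
A family of operators $A$ on $\cD$, depending on $\ell$ and possibly on $t\in\rr$, is \emph{moderate} if $A$ and $A^*$ map each $\cD_p$ to some fixed $\cD_{p'}$, and for all $p,k$ there is $C$ with
\[
\|A\Psi\|_k+\|A^*\Psi\|_k\leq C\ell^Ce^{C|t|}\|\Psi\|_C,\qquad\Psi\in\cD_p.
\]
A family of vectors in a fixed $\cD_p$, or of test functions supported in $\cO\cap\{r\leq C\ell\}$ for a fixed slab $\cO$, is \emph{moderate} if each of its norms grows at most polynomially in $\ell$. A quantity is \emph{negligible} if it is $O(\ell^{-n})$ for every $n$.
\end{definition}
Products of moderate operators are moderate, and $U_t^0$ is moderate.

\subsection{Wick polynomials and Hadamard functionals}
Let $\fF$ be the set of operators
\[
A=\sum_{n\leq p}\int w_n(x_1,\dots,x_n):\!\phi(x_1)\cdots\phi(x_n)\!:,
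\]
where the kernels $w_n$ are symmetric, compactly supported distributions with $\WF(w_n)\cap(\cC^\pm)^n=\emptyset$. It is a $*$-algebra by Wick's theorem \cite{BF,HW1}. It preserves $\cD$, see Appendix~\ref{app:2}. If the kernels of $A$ are supported in $\cM^+$, then
\begin{equation}\label{eq:freemod}
\Gamma(e^{-\beta H/2})A\Omega_0=\Theta_0A^*\Omega_0 .
\end{equation}
Indeed, for tensor products of test functions this is \eqref{eq:onepart}. The general case follows by approximation in H\"ormander's spaces $\cD'_\Gamma$, since $\Gamma(e^{-\beta H/2})$ is closed.

A \emph{Hadamard functional} on $\fF$ is a map $\nu(A)=\sum_n\langle w_n,\nu_n\rangle$, where the $\nu_n\in C^\infty(M^n)$ are symmetric and solve the Klein-Gordon equation in each variable. It is \emph{temperate} if each $|\nu_n|_{k,a}$ grows at most polynomially in $a$. For $\Psi,\Psi'\in\cD_p$, the map $A\mapsto(\Psi|A\Psi')$ is a Hadamard functional with $|\nu_n|_{k,a}\leq C\|\Psi\|_C\|\Psi'\|_C$. Locally there is a converse.

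\begin{lemma}\label{lem:loc}
Let $\nu$ be a Hadamard functional, $a\geq1$ and $p\in\mathbb N$. There are $\Psi_i,\Psi_i'\in\cD_p$ such that $\nu(A)=\sum_i(\Psi_i|A\Psi_i')$ for all $A$ of degree at most $p$ with kernels supported in $D_a$. For every $k$,
\[
\sum_i\|\Psi_i\|_k\|\Psi_i'\|_k\leq Ca^C\sum_{n\leq p}|\nu_n|_{C,a+1},\qquad C=C(k,p).
\]
\end{lemma}
\begin{proof}
Cut off the Cauchy data of $\nu_n$ between $r=a+\frac12$ and $r=a+1$, in every variable. This does not change $\nu(A)$. The new solution equals $G^{\otimes n}h_n$, where $G$ is the causal propagator. We can take $h_n$ smooth, supported in $(\cO\cap\{r\leq a+C\})^n$ for a fixed slab $\cO$, and bounded by \eqref{eq:energy}. By the commutation relations, $n!\langle w_n,Gf_1\otimes\dots\otimes Gf_n\rangle$ equals, up to a power of $i$,
\[
(\Omega_0|[\dots[A,\phi(f_1)],\dots,\phi(f_n)]\Omega_0).
\]
It remains to expand $h_n$ in tensor products, using a partition of unity into unit cells and Fourier series in each cell.
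\end{proof}
The proof also shows that $\nu(A)$ depends only on the operator $A$.

\subsection{Time-ordered products}\label{sec:T}
A \emph{source} $f$ is a finite sum of monomials in $\phi$ and its covariant derivatives, with real, smooth, compactly supported tensor coefficients. Time-ordered products are symmetric multilinear maps $\cT_n$ from sources to $\fF$, with generating series $S(f)=\sum_n\frac{i^n}{n!}\cT_n(f,\dots,f)$. We extend them to complex coefficients by multilinearity.

We use the products constructed by Hollands and Wald \cite{HW2,HW3}, building on \cite{BF,HW1}. They are local and covariant, obey a microlocal spectrum condition and a Wick expansion, and depend smoothly on the metric. These properties are recalled in Appendix~\ref{app:2}, where they are used. Moreover $\cT_1(k\phi)=\phi(k)$, and
\begin{gather}
S(f)^*=S(f)^{-1},\qquad U^0_tS(f)U^0_{-t}=S(f_t),\label{eq:cov}\\
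S(f_1+f_2+f_3)=S(f_1+f_2)S(f_2)^{-1}S(f_2+f_3)\label{eq:causal}
\end{gather}
whenever $\supp f_1\cap J^-(\supp f_3)=\emptyset$. We require the renormalization to respect the wedge reflection as well.
\begin{itemize}
\item[(H3)] The $\cT_n$ satisfy the axioms T1--T9 of \cite{HW2,HW3}, and
\begin{equation}\label{eq:refl}
\Theta_0S(f)\Theta_0=S(f\circ R)^{-1}.
\end{equation}
\end{itemize}
Such products always exist. Indeed, let $\overline M$ be a spacetime $M$ with its time orientation reversed. There is a canonical antilinear isomorphism $c$ between the two Wick algebras which fixes the field. The series $S'_M(f)=c(S_{\overline M}(f))^{-1}$ again satisfies T1--T9, and $S''=S$. If $S$ and $S'$ agree below order $n$, replace $\cT_n$ by $\frac12(\cT_n+\cT_n')$ and continue the inductive construction of \cite{HW2}. This is allowed because, given the lower orders, the axioms are affine conditions on $\cT_n$. We obtain $S=S'$, and covariance under $R:M\to\overline M$ gives \eqref{eq:refl}.

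\begin{proposition}\label{prop:T}
Fix a slab $\cO$, integers $n,k,p$, and the monomials occurring in the sources.
\begin{enumerate}
\item If $f_1,\dots,f_n$ are supported in $\cO\cap\{r\leq\ell\}$ and $\Psi\in\cD_p$, then
\[
\|\cT_n(f_1,\dots,f_n)\Psi\|_k\leq C\ell^C\|\Psi\|_C\prod_i\|f_i\|_{C^C}.
\]
The same holds for the adjoint.
\item Let $f_1$ be $e^{-i\xi x}$ times a fixed source supported in a chart. Let $\xi$ range over a closed cone which meets $\cC^+$ only at $0$ over this support. Then in the displayed estimate $\|f_1\|_{C^C}$ can be replaced by $\langle\xi\rangle^{-q}$, for any $q$.
\end{enumerate}
\end{proposition}
The proof is in Appendix~\ref{app:2}.

\section{Interacting fields}\label{sec:int}
We now define the interacting observables, their symmetries, and a derivative with respect to the coupling constant. Subsect.~\ref{sec:obs} is a variant of the constructions in \cite{BF,FL}, arranged so that the reflection is easy to handle.

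\subsection{Observables and symmetries}\label{sec:obs}
Let $g=g_\ell=\varphi(r/\ell)$, where $\varphi$ is real and smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty[$. Thus $g$ is invariant under $\Phi_t$ and $R$, and $g=1$ near $J(\cB)$.

Let $\eta_\Sigma$ be the characteristic function of $J^+(\Sigma)$. A \emph{step function} is a real smooth function $\eta$ with bounded derivatives, such that $\eta-\eta_\Sigma$ is supported in a slab. We set $\eta^R=1-\eta\circ R$, which is again a step function. The product of $g$ with a difference of step functions has compact support.

We fix once and for all a step function $\chi$, which determines the interaction picture. Let $\cO$ be a large $R$-invariant slab, containing $\supp f$ and the sets where the step functions under consideration differ from $\eta_\Sigma$. Choose an auxiliary step function $\chi_+$ which vanishes near $J^-(\cO)$, and put
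\[
Z(f)=S(\lambda g(\chi_+^R-\chi_+)L+f),\qquad Z=Z(0),\qquad W=S(\lambda g(\chi-\chi_+)L).
\]
Let $W_t$ be defined like $W$, with $\chi_+$ replaced by $(\chi_+)_t$. We define
\begin{equation}\label{eq:defs}
\cS(f)=W^{-1}Z(f)Z^{-1}W,\qquad U_t=W_t^{-1}U^0_tW,\qquad\Theta=W^{-1}Z\Theta_0W.
\end{equation}
These do not depend on $\chi_+$ if $\cO$ is large enough. Indeed, by \eqref{eq:causal} and \eqref{eq:refl}, replacing $\chi_+$ by $\chi_+'$ has the effect
\begin{equation}\label{eq:change}
Z(f)\to YZ(f)\,\Theta_0Y^{-1}\Theta_0,\qquad W\to YW,\qquad W_t\to U_t^0YU^0_{-t}W_t,
\end{equation}
where $Y=Z(\lambda g(\chi_+-\chi_+')L)Z^{-1}$. If $\chi=1$ near $J^+(\supp f)$, then $\cS(f)=W^{-1}S(\lambda g(\chi-\chi_+)L+f)$, which is Bogoliubov's formula.

For an open set $O'$, let $\fA_\ell(O')\subset\fF[[\lambda]]$ be the unital $*$-algebra over $\cc[[\lambda]]$ generated by the Taylor coefficients in $f$ of $\cS(f)$, with $\supp f\subset O'$. The \emph{interacting local field} associated to a field polynomial $O$ is
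\[
\bO(k)=-i\partial_s\cS(skO)|_{s=0}.
\]
In particular we have $\bL$ and $\bphi=\phi+O(\lambda)$. We set $\alpha_tA=U_tAU_{-t}$ and $\theta A=\Theta A\Theta$.

\begin{proposition}\label{prop:int}
\begin{enumerate}
\item $\cS$ is unitary and satisfies \eqref{eq:causal}, so observables in causally disjoint regions commute. $U_t$ is a unitary group, $\Theta$ is an antiunitary involution commuting with it, and
\[
\alpha_t\cS(f)=\cS(f_t),\qquad\theta\cS(f)=\cS(f\circ R)^{-1}.
\]
\item If $\supp f\subset D_a$, the kernels of $\cS(f)$ can be taken with support in $D_{a+C}$, and $\cS(f)$ is independent of $\ell$ for $\ell\geq a+C$.
\item $U_t$ is moderate and strongly continuous on $\cD$. The Taylor coefficients of $\cS$, evaluated on moderate sources, are moderate.
\item For a test function $\vartheta$ supported in a chart and $\xi$ as in Prop.~\ref{prop:T}~(2),
\[
\|\bO(\vartheta e^{-i\xi x})\Psi\|_k\leq C\ell^C\langle\xi\rangle^{-q}\|\Psi\|_C .
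\]
For $\Psi,\Psi'\in\cD_p$, the distribution $(\Psi|\bO(x)\Psi')$ is smooth. For fixed $\ell$, each of its derivatives is locally bounded by some $C\|\Psi\|_C\|\Psi'\|_C$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) follows by inserting \eqref{eq:cov}--\eqref{eq:refl} in \eqref{eq:defs}. One uses $\Theta_0Z\Theta_0=Z^{-1}$ and the freedom to translate $\chi_+$.

(2) Choose $k\in\coinf(M)$ with $\chi+k=1$ near $J^+(\supp f)$. By \eqref{eq:causal} we may replace $\chi_+^R$ by $\chi+k$ in $Z(f)Z^{-1}$. Then $\cS(f)=(W^{-1}Z(f))(W^{-1}Z)^{-1}$. By \eqref{eq:causal} again, both factors depend on $g(\chi-\chi_+)$ only near $J^-(\supp k\cup\supp f)$. Now apply \eqref{eq:speed}.

(3) The statements on $\cS$, and on $U_t$ for $|t|\leq1$, follow from Prop.~\ref{prop:T}. In general write $U_t=(U_{t/n})^n$ with $n=\lceil|t|\rceil$. The coefficient of $\lambda^j$ is a sum of $O(n^j)$ products. Each has at most $j$ factors other than free evolutions, which gives a bound $C\ell^Ce^{C|t|}$.

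(4) The estimate follows from Prop.~\ref{prop:T}. Applied to $\Psi'$, it shows that the wavefront set of $(\Psi|\bO(x)\Psi')$ lies in $\cC^+$. Since $\bO$ is Hermitian we can also apply it to $\Psi$, so this set lies in $\cC^-$ too. It is therefore empty, and the same estimates bound the derivatives.
\end{proof}

By (2), $\cS(f)$ is independent of $\ell$ for large $\ell$. This defines the theory with $g=1$, which we label by $\ell=\infty$, and its algebras $\fA(\cdot)$. The maps $\alpha_t$, $\theta$ are well defined on $\fA$, because on finitely many generators they agree with those of $\fA_\ell(M)$ for large $\ell$.

\subsection{The derivative in the coupling constant}\label{sec:conn}
Let $\ell<\infty$, and write $Z'(k)=\partial_sZ(skL)|_{s=0}$. For a step function $\eta$ we define on $\cD[[\lambda]]$
\[
\nabla^\eta=W^{-1}\circ\big(\partial_\lambda-Z'(g(\eta-\chi_+))Z^{-1}\big)\circ W .
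\]
To see that it does not depend on $\chi_+$, let
\[
Z_\mu=S\big(\mu g(\eta-\chi_+)L+\lambda g(\chi_+^R-\eta)L\big).
\]
Then $\nabla^\eta\Psi=\partial_\mu\big(W^{-1}ZZ_\mu^{-1}W(\mu)\Psi(\mu)\big)|_{\mu=\lambda}$. A change of $\chi_+$ multiplies $Z_\mu$ by $Y(\mu)$ on the left and by $\Theta_0Y(\lambda)^{-1}\Theta_0$ on the right. By \eqref{eq:change} all these factors cancel.

\begin{proposition}\label{prop:conn}
\begin{enumerate}
\item $\nabla^\eta=\partial_\lambda+iB_\eta$, where $B_\eta$ is Hermitian and moderate.
\item One has
\begin{equation}\label{eq:conn}
\nabla^\eta-\nabla^{\eta'}=i\bL(g(\eta'-\eta)),\qquad U_t\nabla^\eta U_{-t}=\nabla^{\eta_t},\qquad\Theta\nabla^\eta\Theta=\nabla^{\eta^R}.
\end{equation}
\item Let $k_\pm\in\coinf(M)$, with $k_+=g\eta$ near $J^-(\supp f)$ and $k_-=g(1-\eta)$ near $J^+(\supp f)$. Then
\[
[\nabla^\eta,\cS(f)]=\partial_s\Big(\cS(sk_+L)^{-1}\,\cS(f+s(k_++k_-)L)\,\cS(sk_-L)^{-1}\Big)\Big|_{s=0}.
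\]
\end{enumerate}
\end{proposition}
\begin{proof}
Statement (1) follows from unitarity and Prop.~\ref{prop:T}. The first two identities in \eqref{eq:conn} follow from the definitions. Since $\partial_\lambda Z=Z'(g(\chi_+^R-\chi_+))$, we also have
\[
W\nabla^\eta W^{-1}=Z\circ\big(\partial_\lambda+Z^{-1}Z'(g(\chi_+^R-\eta))\big)\circ Z^{-1}.
\]
By \eqref{eq:refl}, $\Theta_0Z'(k)Z^{-1}\Theta_0=-Z^{-1}Z'(k\circ R)$. Together these give the third identity.

For $k_+=g(\eta-\chi_+)$ and $k_-=g(\chi_+^R-\eta)$, statement (3) is the Leibniz rule for $\partial_\lambda(Z(f)Z^{-1})$. By \eqref{eq:causal}, the right hand side of (3) depends on $k_\pm$ only near $J^\mp(\supp f)$.
\end{proof}

By Prop.~\ref{prop:int}~(4), $\bL(k)$ makes sense as a sesquilinear form on $\cD$ for every bounded measurable $k$ with compact support. Forms can be multiplied on both sides by the operators above. Covariance and locality extend to them.

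We use the first identity in \eqref{eq:conn} to define $\nabla^\eta$ for any bounded measurable $\eta$ which equals $\eta_\Sigma$ outside a slab. It maps $\cD[[\lambda]]$ to series of antilinear functionals on $\cD$, and \eqref{eq:conn} remains true. We write $\nabla^\Sigma$ for $\nabla^{\eta_\Sigma}$.

\subsection{States}\label{sec:states}
Set $\gamma=i\beta/2$.
\begin{definition}
Two continuous functions $a,b$ on $\rr$ form an \emph{analytic pair} if $a(t)=F(t)$ and $b(t)=F(t+\gamma)$, for a function $F$ which is continuous and $O(e^{C|z|})$ on the strip $0\leq\im z\leq\beta/2$, and holomorphic in its interior.
\end{definition}
For vector valued functions we require this of the scalar products with each $\Psi\in\cD$.

\begin{definition}
A \emph{Hadamard state} is a series $\omega=\sum_j\lambda^j\omega^{(j)}$ of Hermitian Hadamard functionals with $\omega(1)=1$ and $\omega(A^*A)\geq0$ for $A\in\fA$. It is \emph{temperate} if all $\omega^{(j)}$ are temperate. It is \emph{double $\beta$-KMS} if
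\begin{equation}\label{eq:dkms}
\big(\omega(A'\alpha_tA),\ \omega(A'\theta\alpha_tA^*)\big)
\end{equation}
is an analytic pair for all $A\in\fA(\cM^+)$ and $A'\in\fA(\cM^+\cup\cM^-)$.
\end{definition}
As in \cite{DF}, a real series is nonnegative if it vanishes, or if its first nonzero coefficient is positive and of even order. We use the same terms for the theories with $\ell<\infty$. For $\beta'=\beta'_0+O(\lambda)$, the double $\beta'$-KMS condition uses the strip of width $\beta'_0/2$, after applying $\exp(-\frac i2(\beta'-\beta_0')\partial_t)$ to the second function in \eqref{eq:dkms}.

Replacing $F(z)$ by $\overline{F(\bar z+\gamma)}$, we see that \eqref{eq:dkms} implies that
\begin{equation}\label{eq:dkms2}
\big(\omega(\theta\alpha_t(A^*)A'),\ \omega(\alpha_t(A)A')\big)
\end{equation}
is also an analytic pair. If $A'\in\fA(\cM^+)$, then $A'$ commutes with $\theta\alpha_tA^*$, and the two continuations fit together. They give a holomorphic function in $0<\im z<\beta$ with boundary values $\omega(A'\alpha_tA)$ and $\omega(\alpha_t(A)A')$. Thus \emph{a double $\beta$-KMS state is $\beta$-KMS on $\fA(\cM^+)$}.

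\section{Integration over half of the Euclidean section}\label{sec:half}
This section deals only with scalar functions. It contains the estimate responsible for the regularity of the state at the horizon.

\subsection{Analytic pairs}
\begin{lemma}\label{lem:limit}
Let $(a_n,b_n)$ be analytic pairs, bounded by $Ce^{C|t|}$ uniformly in $n$, which converge pointwise to continuous functions $(a,b)$. Then $(a,b)$ is an analytic pair.
\end{lemma}
\begin{proof}
The maximum principle for $e^{-(z-t)^2}F_n(z)$ gives a uniform exponential bound on $F_n$. The function $e^{-z^2}F_n(z)$ is the Poisson integral of its boundary values, and we pass to the limit by dominated convergence.
\end{proof}

For exponentially bounded $a,b$ and $\im z\neq0,\beta/2$, put
\begin{equation}\label{eq:cauchy}
\cK_z(a,b)=\frac1{2\pi i}\int\Big(a(t)\frac{e^{-(t-z)^2}}{t-z}-b(t)\frac{e^{-(t+\gamma-z)^2}}{t+\gamma-z}\Big)dt .
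\end{equation}
For an analytic pair, this equals $F(z)$ inside the strip and $0$ outside.

Next let $E(z)=\pi^{-1/2}\int_{-\infty}^ze^{-w^2}dw$. For an analytic pair, Cauchy's theorem in the two half strips gives
\begin{equation}\label{eq:I}
\begin{aligned}
\cI(a,b):={}&\int_0^{\beta/2}F(is)\,ds\\
={}&i\int\Big((E(t)-\one_{t>0})\,a(t)-(E(t+\gamma)-\one_{t>0})\,b(t)\Big)dt .
\end{aligned}
\end{equation}
Moreover
\begin{equation}\label{eq:Ider}
\partial_\tau\cI\big(a(\tau+\cdot),b(\tau+\cdot)\big)=i\big(a(\tau)-b(\tau)\big).
\end{equation}

\subsection{The estimate at the bifurcation surface}
We call $F\in C^\infty(M)$ \emph{admissible} if $F(\Phi_tx)=O(e^{C|t|})$ locally uniformly in $x$, and if $(F(\Phi_ty),F(R\Phi_ty))$ is an analytic pair for each $y\in\Sigma^+$. We denote the continuation by $F(z,y)$. If $k$ is a bounded function on $\Sigma^+$ with relatively compact support in $\Sigma$, we set
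\[
\cE(kF)=\int_{\Sigma^+}\int_0^{\beta/2}k(y)F(is,y)N(y)\,ds\,d\sigma(y).
\]

We take $\delta$ so small that no nonzero covector $\xi_0dT+\xi_1dX$ with $2\xi_0\leq|\xi_1|$ lies in $\cC^+$ over $\cU$, and we set $\epsilon=\delta/10$. We fix three real smooth functions:
\begin{itemize}
\item $\vartheta(T,X)$, supported in $T^2+X^2<\delta^2$ and equal to $1$ for $T^2+X^2\leq\delta^2/4$;
\item $\zeta$ on $\rr$, equal to $0$ on $]-\infty,-\epsilon]$ and to $1$ on $[\epsilon,\infty[$;
\item $g_\cB$ on $\rr$, supported in $[-\epsilon^2,\epsilon^2]$ and equal to $1$ near $0$.
\end{itemize}
For admissible $F$ we define
\[
I_\cB(F)=\cE\big(g_\cB(u^2)F\big)+i\int_{\cU}g_\cB(X^2-T^2)\big(\one_{T>0}-\zeta(T)\big)F .
\]
The next proposition bounds the sum of these two terms without using any pointwise bound on $F$.

\begin{proposition}\label{prop:horizon}
For every $n_0$ there are $q$ and $C$ with the following property. Let $F$ be admissible, and assume that
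\begin{align}
\Big|\int Fv_t\Big|&\leq e^{n_0|t|}\|v\|_{C^{n_0}},&&v\in\coinf(\cU),\ t\in\rr,\label{eq:hyp1}\\
\Big|\int F\vartheta e^{-i(\xi_0T+\xi_1X)}\Big|&\leq\langle\xi\rangle^{-q},&&2\xi_0\leq|\xi_1|.\label{eq:hyp2}
\end{align}
Then $|I_\cB(F)|\leq C$.
\end{proposition}
\begin{proof}
We rescale $t$ so that $\kappa=1$ and $\beta/2=\pi$. The constants below do not depend on $F$. Set
\[
\tilde F(T,X)=\int_\cB F\,\mathrm J\,d\varpi,\qquad\tilde F(z;u)=\int_\cB F(z,u,\varpi)\,\mathrm J(0,u,\varpi)\,d\varpi .
\]
Then $\cE(g_\cB F)=\int_0^\pi\int_0^\infty g_\cB(u^2)\tilde F(is;u)\,u\,du\,ds$.

\emph{Step 1: continuation in $(T,X)$.} Write $\vartheta\tilde F=F_1+F_2$, where the Fourier transform of $F_1$ is the restriction of that of $\vartheta\tilde F$ to $\{|\xi_1|<2\xi_0\}$. By \eqref{eq:hyp1} and \eqref{eq:hyp2},
\[
|\hat F_1(\xi)|\leq C\langle\xi\rangle^{n_0},\qquad\|F_2\|_{C^{q-3}}\leq C.
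\]
Hence $F_1$ extends holomorphically to $\im T>2|\im X|$, with
\[
|F_1|\leq C(\im T-2|\im X|)^{-n_0-2}.
\]
Since $\hat F_1$ is integrable, the extension is also bounded and continuous up to the real plane, although not uniformly in $F$.

Let $\tanh t_0=\frac14$, and let $\mathcal R$ be the rectangle of points $z=t+is$ with $|t|\leq t_0$ and $0\leq s\leq\pi$. For $z\in\mathcal R$, the point $(T,X)=(u\sinh z,u\cosh z)$ satisfies
\[
\im T-2|\im X|\geq\tfrac12u\sin s .
\]

\emph{Step 2: comparison of the two continuations.} Let $F_3$ be the Taylor polynomial of $F_2$ at the origin, of degree $q-4$. Decompose $ug_\cB(u^2)=\sum_{j\geq0}\psi_j(u)$ for $u>0$, with $\psi_j$ supported in $u\sim2^{-j}\epsilon$ and $|\psi_j^{(k)}|\leq C_k2^{jk}$. The functions
\[
\Delta_j(z)=\int\psi_j(u)\Big(\tilde F(z;u)-(F_1+F_3)(u\sinh z,u\cosh z)\Big)du
\]
are continuous on $\mathcal R$ and holomorphic inside.

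The shift $z\to z+i\pi$ acts on $(u\sinh z,u\cosh z)$ as the reflection $R$. \emph{This is where the value of $\beta$ is used.} By admissibility, the bracket is therefore equal to $F_2-F_3$ on both horizontal sides of $\mathcal R$. Thus
\begin{equation}\label{eq:horiz}
|\Delta_j|\leq C2^{-j(q-3)}\quad\text{on the horizontal sides.}
\end{equation}
We claim that there is an integer $n_1$, depending on $n_0$ but not on $q$, with
\begin{equation}\label{eq:vert}
|\Delta_j(t+is)|\leq C2^{jn_1}(\sin s)^{-n_1}\quad\text{on }\mathcal R.
\end{equation}
For $F_1+F_3$ this follows from Step~1. For $\tilde F(z;u)$ we use \eqref{eq:cauchy}, and split the integral by a smooth partition of unity centered at the integers $n$. Each piece is the integral of $F$ against $v\circ\Phi_{-n}$, for some $v\in\coinf(\cU)$ with
\[
\|v\|_{C^{n_0}}\leq Ce^{-n^2/2}(2^j/\sin s)^{n_0+1}.
\]
So \eqref{eq:hyp1} gives \eqref{eq:vert}.

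Let $\Pi$ be the monic polynomial of degree four which vanishes at the corners of $\mathcal R$. Then $\Pi^{n_1}\Delta_j$ satisfies \eqref{eq:horiz}, and is $O(2^{jn_1})$ on the vertical sides. Seen from any point of the segment $t=0$, the horizontal sides have harmonic measure at least some $c>0$. The two-constants theorem gives
\[
|\Delta_j(is)|\leq C2^{j(n_1-c(q-3))},\qquad0\leq s\leq\pi.
\]
We fix $q$ with $c(q-3)>n_1$ and sum over $j$. The functions $F_2$ and $F_3$ are bounded on the domains of integration, so
\begin{multline}\label{eq:F1}
I_\cB(F)=\int_{Y>0}g_\cB(X^2+Y^2)F_1(iY,X)\,dX\,dY\\
+i\int g_\cB(X^2-T^2)(\one_{T>0}-\zeta(T))F_1(T,X)\,dT\,dX+O(1).
\end{multline}

\emph{Step 3: cancellation.} Fix $X$, and put $h(T)=g_\cB(X^2-T^2)$ and $\tilde h(Y)=g_\cB(X^2+Y^2)$. Then $\tilde h^{(k)}(0)=i^kh^{(k)}(0)$. As $\xi_0\to+\infty$, integration by parts gives
\begin{align*}
\int_0^\infty\tilde h(Y)e^{-\xi_0Y}dY&\sim\sum_k\tilde h^{(k)}(0)\,\xi_0^{-k-1},\\
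i\int(\one_{T>0}-\zeta(T))h(T)e^{i\xi_0T}dT&\sim-\sum_ki^kh^{(k)}(0)\,\xi_0^{-k-1},
\end{align*}
uniformly in $X$. The two expansions cancel. Hence the two integrals in \eqref{eq:F1}, evaluated on the plane wave $e^{i(\xi_0T+\xi_1X)}$, have a sum which decays rapidly in the cone $|\xi_1|<2\xi_0$. Integrating against $\hat F_1$ completes the proof.
\end{proof}

\section{The HHI vector for a cutoff interaction}\label{sec:vector}
In this section $\ell<\infty$, and we solve \eqref{eq:intro}.

\begin{theorem}\label{thm:vector}
There is a moderate family $\Omega=\Omega_0+\sum_{n\geq1}\lambda^n\Omega_n\in\cD[[\lambda]]$ such that:
\begin{enumerate}
\item $U_t\Omega=\Omega$;
\item $\big(\alpha_t(A)\Omega,\ \theta\alpha_t(A^*)\Omega\big)$ is an analytic pair for every $A\in\fA_\ell(\cM^+)$;
\item $(\Psi|\nabla^\Sigma\Omega)=\cE\big(g\,(\Psi|\bL(\cdot)\Omega)\big)$ for every $\Psi\in\cD$.
\end{enumerate}
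\end{theorem}
\begin{proof}
Suppose that $\Omega_0,\dots,\Omega_{n-1}$ are moderate, that (1) and (2) hold modulo $\lambda^n$, and that (3) holds modulo $\lambda^{n-1}$. For $n=1$ this follows from \eqref{eq:freemod}. Unless stated otherwise, we compute modulo $\lambda^n$.

\emph{Step 1: construction of $\Omega_n$.} For $\Psi\in\cD$ let $F(x)=(\Psi|\bL(x)\Omega)$. By Prop.~\ref{prop:int}, $F$ is smooth, and $F\circ\Phi_t$ is exponentially bounded on compact sets. Apply (2) to $A=\bL(k)$, and let $k$ tend to a Dirac mass. Lemma~\ref{lem:limit} shows that $F$ is admissible.

Fix a step function $\eta$. By \eqref{eq:conn}, equation (3) is equivalent to
\begin{equation}\label{eq:ode}
(\Psi|\nabla^\eta\Omega)=\Xi(\Psi):=\cE(gF)+i\int g(\eta_\Sigma-\eta)F .
\end{equation}
We claim that $\Xi$ is given by a moderate vector.

Let $\tilde g=g-g_\cB(u^2)$ in the wedges, with $g_\cB(u^2)$ extended by $0$, and let $\tilde g=0$ on $J(\cB)$. This function is smooth and vanishes near the horizon. Let $\hat E=E(t)$ on $\cM^+$ and $\hat E=1-E(t+\gamma)$ on $\cM^-$. Applying \eqref{eq:I} to $\cE(\tilde gF)$, we find
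\[
\Xi(\Psi)=I_\cB(F)+i\int vF,
\]
where
\[
v=\tilde g(\hat E-\eta_\Sigma)+g(\eta_\Sigma-\eta)-g_\cB(X^2-T^2)(\one_{T>0}-\zeta(T)).
\]
The jumps of the three terms across $\Sigma$ cancel, so $v$ is smooth. It decays like a Gaussian in $t$. More precisely $v=\sum_{l\in\mathbb Z}v^l\circ\Phi_{-l}$, where the $v^l$ are supported in a fixed slab and in $\{r\leq2\ell\}$, and each of their norms is $O(e^{-l^2/2})$.

All vectors $\bL(k)\Omega$ lie in one space $\cD_p$. Fix $k_0$, and let $\|\Psi\|_*$ be the supremum of $|(\Psi|\Psi')|$ over the unit ball of $\bigoplus_{l\leq p}\otimes^l_{\rm s}\fh_{k_0}$. Since $\bL(k_t)=U_t\bL(k)U_{-t}$, Props.~\ref{prop:T} and \ref{prop:int} give
\[
\Big|\int vF\Big|\leq C\ell^C\|\Psi\|_* .
\]
They also give \eqref{eq:hyp1} for some $n_0$, and \eqref{eq:hyp2} for any $q$, up to a factor $C\ell^C\|\Psi\|_*$. Prop.~\ref{prop:horizon} then yields
\[
|\Xi(\Psi)|\leq C\ell^C\|\Psi\|_* .
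\]
By Hilbert space duality, $\Xi$ is represented by a vector with $\|\Xi\|_{k_0}\leq C\ell^C$. This vector does not depend on $k_0$, because $\cD$ is dense. The claim follows.

The coefficient of $\lambda^{n-1}$ in $\partial_\lambda\Omega=\Xi-iB_\eta\Omega$ now defines a moderate vector $\Omega_n$, and (3) holds modulo $\lambda^n$.

\emph{Step 2: a derivative adapted to the wedges.} Define $\tilde\eta$ to be $\zeta(t)$ on $\cM^+$, $1-\zeta(t)$ on $\cM^-$, $1$ on $J^+(\cB)\setminus\cB$, and $0$ on $J^-(\cB)$. It is smooth outside $\cB$, where $\tilde\eta^R=\tilde\eta$. Hence $\nabla:=\nabla^{\tilde\eta}$ commutes with $\Theta$. Write $\dot A=[\nabla,A]$. This operation commutes with $\theta$ and with taking adjoints.

We claim that it preserves $\fA_\ell(\cM^+)$. Let $\supp f\subset\cM^+$. Modify $\tilde\eta$ to a step function $\eta'$, in a neighborhood of $\cB$ which is causally disjoint from $\supp f$. By locality, $[\nabla,\cS(f)]=[\nabla^{\eta'},\cS(f)]$. In Prop.~\ref{prop:conn}~(3) we can now take $k_\pm\in\coinf(\cM^+)$. The claim follows by the Leibniz rule.

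Consider the Hermitian form $Q=\bL(g\,\zeta'(t)\one_{\cM^+})$. From \eqref{eq:conn} we obtain
\begin{equation}\label{eq:flow}
U_t\nabla U_{-t}=\nabla+i\int_0^t\alpha_\tau(Q-\theta Q)\,d\tau .
\end{equation}
By \eqref{eq:Ider}, every analytic pair satisfies
\[
\cI(a,b)+i\int(\one_{t>0}-\zeta)(a-b)\,dt=\int\zeta'(\tau)\,\cI\big(a(\tau+\cdot),b(\tau+\cdot)\big)d\tau .
\]
We apply this to $(F(\Phi_ty),F(R\Phi_ty))$ and integrate against $gN\,d\sigma$. Equation (3) becomes
\begin{equation}\label{eq:araki}
\nabla\Omega=\Psi_Q:=\cI\big(\alpha_t(Q)\Omega,\ \theta\alpha_t(Q)\Omega\big).
\end{equation}

\emph{Step 3: proof of (1) at the next order.} By \eqref{eq:Ider} and the induction hypothesis,
\[
U_t\Psi_Q=\Psi_Q+i\int_0^t\alpha_\tau(Q-\theta Q)\Omega\,d\tau .
\]
With \eqref{eq:flow} this gives $\nabla(U_t\Omega-\Omega)=0$ modulo $\lambda^n$. We know that $U_t\Omega-\Omega=\lambda^n\Psi'+O(\lambda^{n+1})$ for some $\Psi'$. The coefficient of $\lambda^{n-1}$ in the last equation is $n\Psi'$, so $\Psi'=0$.

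\emph{Step 4: proof of (2) at the next order.} Let $a(t)=\alpha_t(A)\Omega$ and $b(t)=\theta\alpha_t(A^*)\Omega$. It suffices to show that $(\partial_\lambda a,\partial_\lambda b)$ is an analytic pair modulo $\lambda^n$. Write $\nabla=\partial_\lambda+iB$. The form $B$ is the sum of an operator and a form $\bL(k)$. We approximate $k$ boundedly by smooth functions. By the induction hypothesis and Lemma~\ref{lem:limit}, $(Ba,Bb)$ is then an analytic pair. It remains to treat $(\nabla a,\nabla b)$.

The forms $\alpha_\tau\theta Q$ commute with $\fA_\ell(\cM^+)$. So \eqref{eq:flow} and \eqref{eq:araki} give
\[
\nabla a=\alpha_t(\dot A)\Omega+a_Q,\qquad\nabla b=\theta\alpha_t(\dot A^*)\Omega+b_Q,
\]
where
\begin{align*}
a_Q(t)&=\alpha_t(A)\Psi_Q-i\int_0^t[\alpha_\tau Q,\alpha_tA]\,\Omega\,d\tau,\\
b_Q(t)&=\theta\alpha_t(A^*)\Psi_Q+\theta\Big(-i\int_0^t[\alpha_\tau Q,\alpha_tA^*]\,d\tau\Big)\Omega .
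\end{align*}
The terms containing $\dot A$ form an analytic pair, by Step~2 and the induction hypothesis.

For $(a_Q,b_Q)$ we make two reductions, both justified by Lemma~\ref{lem:limit} and Prop.~\ref{prop:int}~(3),~(4). First we approximate $g\zeta'\one_{\cM^+}$ boundedly by real functions in $\coinf(\cM^+)$. We may thus assume that $Q=Q^*\in\fA_\ell(\cM^+)$. Next we replace $A$ and $Q$ by their averages over the flow against a narrow Gaussian. Then $A_z=\alpha_zA$ and $Q_z=\alpha_zQ$ are entire in $z$, and exponentially bounded on horizontal strips.

These operators and their products are convergent integrals of elements of $\fA_\ell(\cM^+)$. The induction hypothesis therefore gives $\theta(A'^*)\Omega=\alpha_\gamma(A')\Omega$ for $A'=A_t$ and for $A'=[Q_\tau,A_t]$. Moreover $\Psi_Q=-i\int_0^\gamma Q_\tau\Omega\,d\tau$, and $Q_\tau$ commutes with $\theta A_t^*$. Hence
\begin{align*}
a_Q(z)&=-i\int_0^\gamma A_zQ_\tau\Omega\,d\tau-i\int_0^z[Q_\tau,A_z]\,\Omega\,d\tau,\\
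b_Q(t)&=-i\int_0^\gamma Q_\tau A_{t+\gamma}\Omega\,d\tau-i\int_\gamma^{t+\gamma}[Q_\tau,A_{t+\gamma}]\,\Omega\,d\tau .
\end{align*}
The first function is entire, and $a_Q(t+\gamma)=b_Q(t)$. This last computation is the first order of Araki's expansion \cite{A}. It completes the induction.
\end{proof}

We define
\[
\omega_\ell(A)=(\Omega|A\Omega)/(\Omega|\Omega).
\]
This is an invariant, double $\beta$-KMS Hadamard state of the theory with cutoff $g_\ell$. For each of its coefficients, the seminorms $|\cdot|_{k,a}$ are $O(\ell^C)$, uniformly in $a$.

\section{Comparison of double KMS states}\label{sec:comp}
We show that the double KMS condition determines a Hadamard state in the region $r\ll\ell$, up to negligible errors.

\begin{proposition}\label{prop:comp}
For each $\ell\geq1$, let $\omega,\omega'$ be normalized series of Hermitian Hadamard functionals. Assume that they are double $\beta$-KMS modulo $\lambda^{j+1}$, each for a cutoff radius in $[\ell,2\ell]\cup\{\infty\}$. Assume that each seminorm $|\cdot|_{k,a}$ of each of their coefficients is $O((\ell+a)^C)$.

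Then there is $c>0$ such that, for every coefficient $\nu$ of $\omega-\omega'$ of order at most $j$, all the seminorms $|\nu_n|_{k,c\ell}$ are negligible.
\end{proposition}

We will use the following elementary fact, which we call \emph{interpolation}. Consider a family of smooth functions on regions with a uniform interior cone condition, each derivative of which is polynomially bounded in $\ell$. If the integral against every moderate family of test functions is negligible, then every derivative is uniformly negligible. To see this, test against derivatives of bump functions of width $\ell^{-q}$, with $q$ arbitrarily large. In several variables, products of test functions suffice.

\begin{proof}
By induction we may assume that the coefficients of order less than $j$ are negligible on $\{r\leq c_0\ell\}$, with $c_0\leq1$. Let $\nu$ be the coefficient of order $j$. Then $\nu_0=0$.

Fix $n\geq1$, a slab $\cO$ containing $\{|t|\leq1\}$, and a small $c>0$. Let $f,f_2,\dots,f_n$ be moderate real test functions supported in $\cO\cap\{r\leq c\ell\}$. We take $f$ supported in $\cM^+$, and the others in $\cM^+\cup\cM^-$. Set
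\[
h(x)=\nu_n(x,f_2,\dots,f_n),\qquad h_+(t,y)=h(\Phi_ty),\qquad h_-(t,y)=h(R\Phi_ty).
\]

\emph{Step 1: $h$ satisfies the free KMS conditions approximately.} Write $A_0={:\!\phi(f_2)\cdots\phi(f_n)\!:}$ as a polynomial in the $\phi(f_i)$, and let $A'$ be the same polynomial in the $\bphi(f_i)$. We use \eqref{eq:dkms} with $A=\bphi(f)$ for $\omega$ and for $\omega'$, subtract, and take the coefficient of $\lambda^j$. We obtain an analytic pair of the form
\[
\big(\nu(A_0\phi(f_t))+\varepsilon_1(t),\ \nu(A_0\phi(f_t\circ R))+\varepsilon_2(t)\big).
\]
By Lemma~\ref{lem:loc} and Prop.~\ref{prop:int}~(2),~(3), the $\varepsilon_i$ are $O(\ell^Ce^{C|t|})$. For an infinite cutoff radius, we apply Prop.~\ref{prop:int} with the radius $C(\ell+|t|)$.

If $c$ is small, $\ell$ is large and $|t|\leq c\ell$, the observables involved are the same in the two theories, and their kernels are supported in $D_{c_0\ell-1}$. For such $t$ the $\varepsilon_i$ involve only the lower coefficients of $\omega-\omega'$. They are therefore bounded by a negligible multiple of $e^{C|t|}$. The same bounds hold for $\varepsilon_i'$, as we see by replacing $f$ with $-Vf$.

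By Wick's theorem, $\nu(A_0\phi(f_t))$ is $h(f_t)$ plus multiples of the $\Lambda(f_i,f_t)$. The pairs $(\Lambda(f_i,f_t),\Lambda(f_i,f_t\circ R))$ are analytic by \eqref{eq:onepart}. We argue in the same way with \eqref{eq:dkms2}.

The boundary values of $\cK_z$ at $z=-i0$ and $z=\gamma+i0$ vanish on analytic pairs. They are bounded by $C^1$ norms with a Gaussian weight. Hence for these two values of $z$,
\begin{equation}\label{eq:neg}
\cK_z\big(h(f_t),h(f_t\circ R)\big)\ \text{ and }\ \cK_z\big(h(f_t\circ R),h(f_t)\big)\ \text{ are negligible.}
\end{equation}

\emph{Step 2: a Euclidean solution.} Put $v_\pm(z,y)=\cK_z(h_\pm(\cdot,y),h_\mp(\cdot,y))$. These functions are convolutions in $t$, so they solve the Klein-Gordon equation with $\partial_t$ replaced by $\partial_z$. They are smooth up to the lines $\im z=0,\beta/2$ from either side, and up to $y\in\cB$. By \eqref{eq:energy}, their derivatives are polynomially bounded in $\ell$ for bounded $z$ and $r\leq\ell$.

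By the Plemelj formulas, the boundary values of $v_\pm$ from inside the strip are $h_\pm$ and $h_\mp$, plus the boundary values from outside. By \eqref{eq:neg} and interpolation, the latter are negligible with all derivatives for $|t|\leq\frac12$ and $r\leq c\ell/2$.

Define $v$ on $(\rr/\beta\mathbb Z)\times\Sigma^+$ by
\[
v(s,y)=\begin{cases}v_+(is,y),&0<s<\beta/2,\\ v_-(is-\gamma,y),&\beta/2<s<\beta.\end{cases}
\]
On each half, $v$ solves the Wick rotated Klein-Gordon equation, whose inverse metric is
\[
N^{-2}(\partial_s-i\rw)^2+\rh^{-1}.
\]
The jumps of $v$ and of its derivatives at $s=0,\beta/2$ are negligible on $\{r\leq c\ell/2\}$. Since $V$ vanishes on $\cB$, so does $\partial_sv$. Hence $N^{-1}\partial_sv$ is also polynomially bounded, and its jumps are negligible.

\emph{Step 3: the energy estimate.} On $(\overline{dv},dv)$, the real part of the inverse metric is
\[
N^{-2}|\partial_sv|^2+|d_yv|_{\rh}^2-N^{-2}|\rw\cdot d_yv|^2 .
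\]
By \eqref{eq:unif} this is equivalent to $N^{-2}|\partial_sv|^2+|d_yv|_{\rh}^2$.

Let $\psi(r)$ be a real cutoff supported in $\{r\leq c\ell/2\}$. Multiply the equation by $\psi^2\bar v$, and integrate over each half with the measure $N\,ds\,d\sigma$. There is no contribution from $\cB$, since the flux through $\{u=u_0\}$ is $O(u_0)$. The boundary terms at $s=0,\beta/2$ are integrals of $\psi^2\bar vN^{-1}(\partial_s-i\rw)v\,d\sigma$, and they cancel up to a negligible error. We take real parts and use the Cauchy-Schwarz inequality to obtain
\[
m^2\|\psi v\|_{L^2}^2\leq C\|d\psi\|_\infty^2\|v\|^2_{L^2(\supp\psi)}+O(\ell^{-\infty}).
\]
We iterate this with $q$ nested cutoffs between $r=c\ell/4$ and $r=c\ell/2$. Each step gains a factor $C_q\ell^{-2}$. Since $q$ is arbitrary, the $L^2$ norm of $v$ on $\{r\leq c\ell/4\}$ is negligible.

By interpolation, all derivatives of $v$ are negligible there. The same then holds for $h_\pm$ and $\partial_th_\pm$ at $t=0$, with all their $y$-derivatives. As in Step~2 we can divide by $N$, so the Cauchy data of $h$ are negligible on $\{r\leq c\ell/4\}$. By \eqref{eq:energy}, $\nu_n(f_1,\dots,f_n)$ is negligible for all moderate $f_i$ supported in $(\cM^+\cup\cM^-)\cap\cO\cap\{r\leq c\ell/5\}$. Since $\Sigma$ lies in the closure of the wedges, a last interpolation shows that $|\nu_n|_{k,c\ell/6}$ is negligible. The constant $c$ does not depend on $n$ or $k$.
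\end{proof}

\section{The interacting HHI state}\label{sec:proof}
We can now prove Thm.~\ref{thm:main}.

\subsection{The adiabatic limit}
Apply Prop.~\ref{prop:comp} to $\omega_\ell$ and $\omega_{\ell'}$ with $\ell\leq\ell'\leq2\ell$, and sum over dyadic scales. At each order in $\lambda$, $\omega_\ell$ converges in all the seminorms $|\cdot|_{k,a}$. The limit $\omega_{\rm HHI}$ is a normalized series of Hermitian Hadamard functionals. At each order, $\omega_{\rm HHI}-\omega_\ell$ is negligible on some region $\{r\leq c\ell\}$. Since the seminorms of $\omega_\ell$ are $O(\ell^C)$, $\omega_{\rm HHI}$ is temperate.

By Lemma~\ref{lem:loc} and Prop.~\ref{prop:int}~(4), the expectation value of each interacting local field is smooth on $M$. For the same reason, the two-point functions of these fields have wavefront set in $\cC^-\times\cC^+$.

Invariance passes to the limit by Prop.~\ref{prop:int}~(2). So do the functions in \eqref{eq:dkms}, pointwise in $t$. To apply Lemma~\ref{lem:limit} we need a bound which is uniform in $\ell$. Let $c'>0$ be small.
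\begin{itemize}
\item For $|t|\geq c'\ell$, the bound $C\ell^Ce^{C|t|}$ is at most $C'e^{C'|t|}$.
\item For $|t|\leq c'\ell$, the observables agree with those for the cutoff radius $C\langle t\rangle$, and their kernels are supported in $D_{C\langle t\rangle}$. In this region the seminorms of $\omega_\ell$ are $O(\langle t\rangle^C)$, uniformly in $\ell$. Lemma~\ref{lem:loc} gives the bound $Ce^{C|t|}$.
\end{itemize}
Hence $\omega_{\rm HHI}$ is double $\beta$-KMS. By Subsect.~\ref{sec:states} it is $\beta$-KMS on $\fA(\cM^+)$.

\subsection{Positivity}
If $\Sigma$ is compact, then $g=1$ and $\omega_{\rm HHI}$ is a vector state. Otherwise an argument is needed, because positivity of formal series is not preserved by limits.

Let $\fh^+$ be the closure of $e(\coinf(\cM^+))$. It is invariant under $e^{itH}$, so by \eqref{eq:onepart} it contains $e(\coinf(\cM^-))$. Hence $\fh^+=\fh$ by Subsect.~\ref{sec:freeHHI}. Quasi-free KMS states of the Klein-Gordon field on a connected stationary spacetime have the Reeh-Schlieder property \cite{St}. So $e(\coinf(O'))$ is dense in $\fh$ for every nonempty open set $O'\subset\cM^+$.

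Any $A_0\in\fF$ commutes with the free field in some such set $O'$, far out in an end. Therefore $A_0\Omega_0=0$ implies $A_0=0$. If $A=\lambda^jA_0+O(\lambda^{j+1})$ with $A_0\neq0$, then
\[
\omega_{\rm HHI}(A^*A)=\lambda^{2j}\|A_0\Omega_0\|^2+O(\lambda^{2j+1})
\]
is a real series with positive leading coefficient. This completes the proof of (1) and (2).

\subsection{Uniqueness}
Apply Prop.~\ref{prop:comp} to two fixed temperate double $\beta$-KMS states, both with infinite cutoff radius. Their difference does not depend on $\ell$ and is negligible, so it vanishes. This proves (3).

\subsection{The temperature}
We prove (4) by a scaling argument in the spirit of \cite{HNS}. Use normal coordinates on $\cB$ centered at one of its points. Let $f,f'$ be nonzero, nonnegative test functions supported in the wedge $\{X>|T|\}$ of $\rr^d$, and put $f^\varepsilon(x)=\varepsilon^{-d}f(x/\varepsilon)$. Dilations commute with $\Phi_t$ and $R$.

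By the Hadamard property, $\varepsilon^{d-2}\Lambda(f'^\varepsilon,f^\varepsilon)$ converges as $\varepsilon\to0$ to $\Lambda_0(f',f)$, where $\Lambda_0$ is the massless Minkowski two-point function \cite{SV2}. The same holds with $f$ replaced by $f_t$, $f_t\circ R$ or their $t$-derivatives. By the Cauchy-Schwarz inequality in $\fh$, these expressions are bounded uniformly in $\varepsilon$ and $t$. If $\nu$ is a temperate Hadamard functional, the corresponding expressions with $\nu_2$ in place of $\Lambda$ are $O(\varepsilon^{d-2}e^{C|t|})$, by \eqref{eq:energy}. Set
\[
a_0(t)=\Lambda_0(f',f_t),\qquad b_0(t)=\Lambda_0(f',f_t\circ R).
\]
The function $b_0$ is positive and tends to $0$ at infinity, so it is not constant.

Let $\omega$ be a temperate Hadamard state which is double $\beta'$-KMS. At order zero, Lemma~\ref{lem:limit} shows that $(a_0,b_0)$ is an analytic pair for the width $\beta_0'/2$. By \eqref{eq:onepart} it is also one for the width $\beta/2$. If $\beta_0'\neq\beta$, the continuation has an imaginary period. It then extends to a bounded entire function, which is impossible. So $\beta_0'=\beta$.

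Suppose next that $\beta'=\beta+c\lambda^j+O(\lambda^{j+1})$ with $j\geq1$. By Prop.~\ref{prop:comp}, $\omega=\omega_{\rm HHI}+\lambda^j\nu+O(\lambda^{j+1})$. Subtracting the two KMS conditions at order $j$, we see that
\[
\Big(\nu_2(f'^\varepsilon,f^\varepsilon_t),\ \ \nu_2(f'^\varepsilon,f^\varepsilon_t\circ R)-\tfrac{ic}2\,\partial_t\Lambda(f'^\varepsilon,f^\varepsilon_t\circ R)\Big)
\]
is an analytic pair. We multiply by $\varepsilon^{d-2}$ and let $\varepsilon\to0$. Then $(0,cb_0')$ is an analytic pair, which forces $c=0$. This proves (4) and completes the proof of Thm.~\ref{thm:main}. \qed

\appendix
\section{}
We need the wavefront set of a bounded \emph{sequence} of distributions. It is defined as usual, with rapid decay required uniformly for all large indices. The rules of \cite[Sect.~8.2]{Ho} for products, tensor products and integration hold, with the same proofs, for such sequences and for distributions with values in Hilbert spaces.

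By a \emph{sequence of translates} we mean the restrictions to a fixed bounded subset of $\rr^d$ of the pullbacks by $y\mapsto y+y_l$, where $y_l\to\infty$ in one of the ends. For such a sequence, $\cC^\pm$ denote the Minkowski cones.

\subsection{The one-particle map}\label{app:1}
\begin{lemma}\label{lem:e}
For every $k$, $e$ is an $\fh_k$-valued distribution with wavefront set in $\cC^+$. Every sequence of translates of $e$ is bounded and has wavefront set in $\cC^+$.
\end{lemma}
\begin{proof}
By \cite[Sect.~9]{G}, the Cauchy surface covariance of the free HHI state is the product of the charge matrix and the Calder\'on projector $c^+$. The latter is associated to the Wick rotated operator $K$ on the smooth Euclidean section, and to its half $M_+$, whose boundary is $\Sigma$. The map $K:H^1\to H^{-1}$ is invertible. By (H2), $K$ is uniformly elliptic with uniformly smooth coefficients. Hence $K^{-1}:H^k\to H^{k+2}$ is bounded for $k\geq0$.

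Let $h\in\coinf(\Sigma;\cc^2)$. A finite Taylor expansion at $\Sigma$ gives a function $w$ with Cauchy data $h$, such that $Kw$ vanishes to order $k$ on $\Sigma$ and $\|w\|_{H^{k+2}}\leq C\|h\|_{H^C}$. By Green's formula, $h-c^+h$ is the Cauchy datum of $K^{-1}(\one_{M_+}Kw)$. Thus
\[
\|c^+h\|_{H^k}\leq C\|h\|_{H^C}.
\]

Up to constant matrices, $\varrho u_{e(f)}=c^+\varrho Gf$. The energy estimates now give $\|e(f)\|_k\leq C\|f\|_{C^C}$ for $f$ supported in a unit cell of a slab, uniformly in the cell. By duality we also get $\|\varrho u_\psi\|_{H^{-C}}\leq C\|\psi\|$. Interpolating between Sobolev norms, we see that rapid decay in $\fh$, together with polynomial bounds in every $\fh_k$, implies rapid decay in every $\fh_k$. So it suffices to prove the wavefront statements in $\fh$.

For $e$ itself this is the Hadamard condition \cite{SVW}. For translates we argue as in \cite{SV1}. Using $j$, we may assume that the end lies in $\cM^+$. Since $e\circ P=0$, covectors which are not null for the Minkowski metric are excluded by ellipticity. It remains to exclude covectors $\xi$ with time component $\tau\leq-c|\xi|$.

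Take a cutoff of the form $\vartheta_0*\vartheta_1$, where $\vartheta_0\in\coinf(\rr)$ and the convolution is in $t$. With $f=\vartheta_1e^{-i\xi x}$ we have
\[
e\big((\vartheta_0*\vartheta_1)e^{-i\xi x}\big)=\hat\vartheta_0(\tau-H)e(f).
\]
On the spectral subspace $H\geq\tau/2$, the first factor decays rapidly. On its complement, \eqref{eq:onepart} gives
\[
\|\one_{H<\tau/2}\,e(f)\|\leq e^{\beta\tau/4}\|e(f\circ R)\|.
\]
Both bounds are uniform under translations.
\end{proof}

\subsection{Proof of Prop.~\ref{prop:T}}\label{app:2}
\emph{The Wick expansion.} By the commutator axiom, $\cT_n$ is a finite sum of terms
\begin{equation}\label{eq:wick}
\int\mathsf t(x_1,\dots,x_n)f_1(x_1)\cdots f_n(x_n):\!O_1(x_1)\cdots O_n(x_n)\!:.
\end{equation}
Here the $O_i$ are monomials, $f_i$ now denotes a coefficient of the source, and $\mathsf t$ is the expectation value of a time-ordered product in $\Omega_0$.

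The microlocal spectrum condition \cite[T3]{HW2} says that every $(x_i,\xi_i)_{i\leq n}\in\WF(\mathsf t)$ arises from a graph of null geodesics joining the $x_i$. Each edge contributes a covector at both of its endpoints, and $\xi_i$ is the sum of the contributions at the vertex $i$. If the endpoints coincide, the two contributions cancel. Otherwise the earlier endpoint receives a null covector in one fixed cone, and the later endpoint receives one in the opposite cone. We claim that on $\WF(\mathsf t)$,
\begin{equation}\label{eq:mu}
\xi_2,\dots,\xi_n\in\cC^\pm\ \Longrightarrow\ \xi_1\in\cC^\mp\setminus\{0\}.
\end{equation}
Group together the vertices which coincide. If no nontrivial edge joins two distinct points, the covectors in each group sum to zero, and \eqref{eq:mu} follows. Otherwise consider an earliest and a latest endpoint of such edges. Their total covectors are nonzero and lie in opposite cones. The group whose total lies in $\cC^\mp$ must contain $x_1$, and \eqref{eq:mu} follows again.

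\emph{Sources in a fixed compact set.} Expand the normal product in \eqref{eq:wick} into creation and annihilation operators, and apply it to $\Psi$. The annihilation operators produce a smooth function of $(x_1,\dots,x_n)$ with values in a tensor power of $\fh_k$. Each of its derivatives is bounded by some $C\|\Psi\|_C$. The creation operators tensor this function with a product of factors $e(x_i)$ and their derivatives. By Lemma~\ref{lem:e}, that product is a distribution with values in a tensor power of $\fh_k$, and its wavefront set lies in $(\cC^+)^n$.

By \eqref{eq:mu}, $\WF(\mathsf t)$ does not meet $(\cC^-)^n$. So the product with $\mathsf t$ is defined, which gives (1). The same argument shows that $\fF$ preserves $\cD$.

Now integrate out $x_2,\dots,x_n$. A covector in the resulting wavefront set has the form $\xi_1+\xi_1'$ with $\xi_1'\in\cC^+$. Here $(\xi_i)$ is zero or lies in $\WF(\mathsf t)$, and $\xi_2,\dots,\xi_n\in\cC^-$. By \eqref{eq:mu}, $\xi_1\in\cC^+$. This gives (2).

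\emph{Sources in a translate of a bounded set.} We show that the bound in (1) is uniform under translations in the ends. Arguing by contradiction, it suffices to prove a uniform bound along some subsequence of any sequence $y_l\to\infty$.

Modify the translated metrics $\rg_l$ outside a large double cone, so that they equal the Minkowski metric $\rg_\infty$ outside a fixed compact set. By (H2), after passing to a subsequence, $\|\rg_l-\rg_\infty\|_{C^l}\leq2^{-l^2}$. Let $\vartheta$ be a bump function supported close to $1$, with $\vartheta(1)=1$. Summing over large $l$,
\[
\rg^{(s)}=\rg_\infty+\sum_l\vartheta(2^ls)(\rg_l-\rg_\infty)
\]
is a smooth family of globally hyperbolic metrics which passes through the $\rg_l$. The states which equal the Minkowski vacuum in the far past form a smooth family of Hadamard states. Let $\Lambda'_l$ be their two-point functions at $s=2^{-l}$, and $\mathsf t_l'$ their expectation values of time-ordered products.

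The smoothness axiom \cite[T4]{HW2} concerns these expectation values as distributions in $(s,x_1,\dots,x_n)$. It states that on their wavefront set $(\xi_i)$ is nonzero and satisfies the graph condition for $\rg^{(s)}$. Hence the sequence $\mathsf t'_l$ is bounded, and its wavefront set satisfies \eqref{eq:mu}.

Let $\Lambda_l$ be the translates of $\Lambda$. By Lemma~\ref{lem:e}, the sequence $\Lambda_l-\Lambda_l'$ has wavefront set in $\cC^-\times\cC^+$ on the double cone. It is symmetric, so this set is empty, and the sequence is bounded in $C^\infty$. By local covariance and Wick's theorem, the translates $\mathsf t_l$ are finite sums of terms $\mathsf t'_l$ multiplied by products of derivatives of $\Lambda_l-\Lambda_l'$. They therefore form a bounded sequence satisfying \eqref{eq:mu}. The argument for a fixed compact set now applies uniformly in $l$.

\emph{General sources.} Split each $f_i$ by a partition of unity of the slab into unit cells. This produces $O(\ell^{n(d-1)})$ terms. In each term, group the cells into clusters which are mutually causally disjoint. By \eqref{eq:speed} the clusters can be taken of bounded diameter. By \eqref{eq:causal}, $\cT_n$ is the product of the time-ordered products of the clusters. Each cluster lies in a fixed compact set or in a translate of a fixed bounded set, so (1) follows. In (2) the cluster of $f_1$ lies in a fixed compact set, so (2) follows as well. Finally, by unitarity, $\cT_n^*$ is a finite sum of products of time-ordered products. \qed

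\end{document}
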